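# Fully Dynamic Submodular Maximization against an Adaptive Adversary, with and without Randomness

Claude

*Autonomous unpublished manuscript*

## Abstract

A $(1/2-\epsilon)$-approximate maximizer of a monotone submodular function under a cardinality constraint can be maintained through insertions and deletions with poly-logarithmically many oracle queries per update. The known algorithms are randomized, and they require that the updates do not depend on the solutions they report. We show that the second requirement can be removed and the first cannot.

Our main result is a randomized $(1/2-\epsilon)$-approximation with poly-logarithmic *worst-case* query complexity against an *adaptive* adversary, even one that sees the algorithm's entire memory. The ratio is optimal. We then prove that every deterministic algorithm with a constant approximation ratio needs $n^{\Omega(1)}$ amortized queries on streams of length $n$. Finally, for every $\delta>0$ we give a deterministic constant-factor approximation with $O(n^\delta)$ queries per update.

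## 1 Introduction

Selecting a few representative items from a large collection is a basic task in summarization, recommendation and feature selection. It is commonly modeled as maximizing a monotone submodular function over sets of size at most $k$. On a fixed collection, the greedy algorithm gives a $(1-1/e)$-approximation [NWF78].

When the collection changes, running greedy after every change is too expensive. Lattanzi, Mitrović, Norouzi-Fard, Tarnawski and Zadimoghaddam [LMN+20] and Monemizadeh [Mon20] therefore introduced the fully dynamic version of the problem. On a stream of $n$ insertions and deletions, a $(1/2-\epsilon)$-approximation can be maintained with $\mathrm{poly}(\log n,1/\epsilon)$ expected amortized queries [LMN+20, BBG+23]. Chen and Peng [CP22] showed that this ratio is the right one: for constant $\epsilon>0$ and sufficiently large $k$, ratio $1/2+\epsilon$ requires $n^{\tilde\Omega(\epsilon)}/k^3$ amortized queries.

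These algorithms assume an *oblivious* adversary, which fixes the stream in advance. They choose each solution element at random from a large pool, so that a deletion is unlikely to hit it. This reasoning fails as soon as the solution influences the data. A recommended product sells out, a displayed post is taken down, or an outer algorithm repeatedly extracts the current solution. To our knowledge, no constant-factor approximation with $n^{1-\Omega(1)}\mathrm{poly}(k)$ queries per update was known for such *adaptive* streams. In particular, no deterministic one was known.

**Our contribution.** We determine the role of both obliviousness and randomness.

- **Obliviousness is unnecessary** (Theorem 5.3). A randomized algorithm maintains a $(1/2-\epsilon)$-approximation against an adaptive adversary with $\mathrm{poly}(\log n,1/\epsilon)$ queries in *every* update. With high probability, the guarantee holds at all times.
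- **Randomness is necessary** (Theorem 6.1). For every constant $\alpha>0$ and all sufficiently large $k$, a deterministic $\alpha$-approximation needs $n^{\Omega_\alpha(1)}/k^3$ amortized queries. The bound is unconditional.
- **Any polynomial budget suffices deterministically** (Theorem 6.2). For every $\delta>0$, a deterministic algorithm maintains a $2^{-O(1/\delta)}$-approximation with $2^{O(1/\delta)}n^\delta$ queries in every update.

Thus, with poly-logarithmically many queries, the best constant ratio is $1/2$ for randomized algorithms against either adversary, and deterministic algorithms achieve no constant ratio.

**Related work.** Dynamic submodular maximization has been extended to matroids [DFL+23, BBG+24], most recently with ratio $1/4-\epsilon$ and poly-logarithmic expected amortized query complexity [BGH+26]. These results also assume an oblivious adversary. Work on consistency [DFL+26] bounds a different resource, the number of changes to the solution.

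Some deletion-robust summaries tolerate adaptive deletions. Examples are the cascade of disjoint solutions of [MKK17] and the partitioned thresholds of [MBN+17]. Their processing cost grows with the number of deletions to be tolerated. Our deterministic algorithm builds on both ideas and arranges the solutions in a tree to avoid this cost.

For dynamic $k$-center, Bateni et al. [BEF+23] proved deterministic upper and lower bounds, and Grilnberger and Skarlatos [GS26] obtained a randomized constant-factor approximation against an adaptive adversary. Our lower bound adapts the bounded-degree metric adversary of [BEF+23]. It also uses the capping trick of [CP22], which makes large queries useless. The new ingredient is a way to turn an arbitrary graph metric into a submodular function.

Our randomized algorithm uses the thresholding of [BMKK14], the levels of [LMN+20], and the sample-and-filter technique of [BRS19, FMZ19] with a binary search as in [BBG+23]. Levels are rebuilt in the background as in [OvL81]. Maintaining a well-spread fractional solution and rounding it is a known approach to adaptive adversaries in dynamic matching [Waj20, BGS20].

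## 2 Preliminaries

Let $f:2^U\to\mathbb R_{\ge0}$ be monotone and submodular with $f(\emptyset)=0$. Write $f(X\mid Y)=f(X\cup Y)-f(Y)$. Every such function satisfies

$$f(X)\le f(Y)+\sum_{x\in X}f(x\mid Y).\tag{1}$$

Moreover, for any sequence $x_1,\dots,x_r$, possibly with repetitions, and any $J\subseteq\{1,\dots,r\}$,

$$f(\{x_j:j\in J\})\ge\sum_{j\in J}f(x_j\mid\{x_1,\dots,x_{j-1}\}).\tag{2}$$

Suppose a random set $Y\subseteq X$ contains each element of $X$ with probability at least $p$, with arbitrary correlations. Taking expectations in (2) gives

$$\mathbb E f(Y)\ge p\,f(X).\tag{3}$$

**Dynamic streams.** Starting from the empty set, at most $n\ge2$ insertions and deletions arrive. The bound $n$ is known, and we may assume $k\le n$. A reinserted element is treated as a new copy. Let $V_t$ be the set of *live* elements after $t$ updates, and let $\mathrm{OPT}_t=\max\{f(S):S\subseteq V_t,\ |S|\le k\}$. An $\alpha$-approximation reports, after each update, a set $S_t\subseteq V_t$ with $|S_t|\le k$ and $f(S_t)\ge\alpha\,\mathrm{OPT}_t$.

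**The adversary.** The function $f$ is fixed before the execution. The adversary knows $f$ and has unlimited computing power. Before choosing an update, it sees the algorithm's memory and all coins tossed so far.

**Cost.** As in [LMN+20, CP22], the cost of an algorithm is the number of queries it makes to a value oracle for $f$. Our algorithms query sets of previously inserted elements. If only live elements may be queried, the same bounds hold in the amortized sense (Remark C.1). Our lower bound allows queries to any subset of $U$.

The bounds concern queries only. The randomized algorithm spends time proportional to $k$ to draw a set that it queries, and it may replace its whole solution in one update.

## 3 Overview of the approach and intuition

An adaptive adversary can destroy any set that it has seen. We therefore maintain a *distribution* over solutions and report a fresh sample after each update. The distribution is described by a *plan*, a list of pools from each of which one uniformly random element is drawn. The plan need not be secret. If every pool is large, then few deletions change every pool only slightly, however they are chosen.

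**Handling insertions.** The plan is built in $O(\log n)$ levels. Level $\ell$ is rebuilt every $2^\ell$ updates. It receives $2^\ell\,\mathrm{polylog}(n)$ elements, namely the recent insertions and the elements left over by level $\ell+1$. It extends the plan until a constant fraction of them have small *expected* marginal value, and it passes on the rest. Decisions refer to the distribution and never to one sample, so they remain valid when the sample is replaced.

**Handling deletions.** Two difficulties arise because a marginal value can be $k$ times larger than the threshold, which is about $\mathrm{OPT}/(2k)$.

First, estimating one expected marginal may take $\Omega(k)$ samples. We cap marginals at $1/\epsilon$ times the threshold and show that the capped values still certify the approximation.

Second, a tiny part of a pool may carry most of its value through rare but very large marginals. The adversary knows $f$ and can delete exactly that part. We prevent this by first adding *guard* pools. It is cheap to test whether a small random sample brings the marginal of an element below a given value with probability $1/2$. If it does, then $O(\log n)$ independent samples do so with high probability. Repeating this for decreasing values bounds the true expected marginals, although we never estimate them. All guards together use only $\epsilon k$ pools.

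**Without randomness.** For the lower bound, we let the value of a set measure how scattered it is in a metric. The number of well-separated points at one distance scale is not submodular. However, any given submodular inequality can fail at only a few scales. We sum over many scales and repair the remaining error with a concave function of the cardinality. An adversary can then keep the reported solution clustered while a scattered solution exists.

For the deterministic algorithm, we arrange many threshold solutions in a tree. An element stays at a node only if all children of the node refuse it. This forces every child to have at least half the value of its parent. A valuable root thus yields many disjoint valuable leaves, while each element visits only one path.

## 4 The algorithm

Fix a guess $\gamma>0$ for the optimum, and set

$$g=\min\{f,\gamma\},\qquad \tau=\frac{\gamma}{2k}.$$

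The function $g$ is monotone and submodular. We aim to report a good solution whenever $\mathrm{OPT}_t\ge\gamma$. Appendix C removes the guess.

**Levels.** We describe the levels for integer parameters $b\ge2$ and $c\ge4$, since the deterministic algorithm uses them too. Let $T=\lceil\log_b n\rceil$, and define

$$m_0=a_0=0,\qquad m_\ell=c\,b^\ell,\quad a_\ell=4b^\ell\quad(\ell\ge1).$$

There is a *record* $(\ell,s)$ for each level $\ell$ and each timestamp $s$ divisible by $b^\ell$. It holds a summary and a *leftover* set of at most $m_\ell$ elements. Records with $s\le0$ are empty. The *parent* of $(\ell,s)$ is $(\ell+1,s')$, where $s'$ is the largest multiple of $b^{\ell+1}$ with $s'+b^{\ell+1}\le s$. Parents at level $T$ have $s'\le0$, so only levels $0,\dots,T-1$ are built.

The *input* $P$ of $(\ell,s)$ consists of the elements of $V_s$ that are in the parent's leftover or were inserted during $(s',s]$. The record is computed from $P$ and the parent's summary by a procedure LEVEL-CONSTRUCT. Its leftover is a subset of $P$. We say that the record *settles* the other elements of $P$.

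For $\ell\ge1$, the computation is spread evenly over updates $s+1,\dots,s+b^\ell$, and it ignores the content of these updates. Record $(0,t)$ is computed in full at the end of update $t$. Each parent is therefore ready when it is needed. The *active* records at time $t$ are $(0,t)$ and its ancestors with positive timestamps.

**Plans.** In the randomized algorithm, a summary is a *plan*: a sequence $\pi=(Q_1,\dots,Q_r)$ of nonempty sets, called pools. Let $R(\pi)=\{x_1,\dots,x_r\}$, where the $x_j$ are independent and $x_j$ is uniform in $Q_j$. We write $\pi P^j$ for $\pi$ followed by $j$ copies of $P$.

Each pool is labeled *guard* or *main*. A plan is *full* if it has $k$ main pools. The capped marginal of an element $e$ is

$$\nu(e\mid\pi)=\mathbb E\min\{g(e\mid R(\pi)),\ \tau/\epsilon\}.$$

By submodularity, it does not increase when $\pi$ is extended.

**Parameters.** Let $0<\epsilon\le1/20$, and set

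$$\Lambda=\lceil\log_2(2n/\epsilon)\rceil,\qquad b=2,\qquad c=\lceil2304\Lambda^4/\epsilon^2\rceil .$$

Let $I$ be the largest nonnegative integer with $48\Lambda^3 2^I\le\epsilon k$, or $0$ if there is none. Note that $I,T\le\Lambda$.

In the procedures below, $\pi$ starts as a copy of the parent's plan. GUARD and PEELING modify $\pi$, $P$ and $Z$ in place.

> **Algorithm 1** LEVEL-CONSTRUCT$(\ell,P,\pi)$
> 1. If $|P|\le m_\ell$, return $\pi$ with leftover $P$.
> 2. Set $Z\gets\emptyset$. If $\ell\ge1$, run GUARD.
> 3. While $|P|>m_\ell/2$ and $\pi$ is not full, run PEELING.
> 4. Return $\pi$. The leftover is $\emptyset$ if $\pi$ is full, and $Z\cup P$ otherwise.

> **Algorithm 2** GUARD
>
> For each stage $i=1,\dots,I$:
> 1. Let $\sigma$ be the plan consisting of $24\Lambda 2^i$ copies of $P$.
> 2. For each $e\in P$, estimate $p_e=\Pr[g(e\mid R(\sigma))>\gamma/2^i]$.
> 3. Append $\Lambda$ copies of $\sigma$ to $\pi$, as guard pools.
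> 4. Move from $P$ to $Z$ every element whose estimate exceeds $3/8$.

> **Algorithm 3** PEELING
> 1. Let $k'$ be $k$ minus the number of main pools of $\pi$. Define $A(j)=\frac1{|P|}\sum_{e\in P}\nu(e\mid\pi P^j)$.
> 2. Set $lo\gets-1$ and $hi\gets k'$. While $hi-lo>1$, estimate $A(j)$ for $j=\lfloor(lo+hi)/2\rfloor$. Set $lo\gets j$ if the estimate is at least $(1-3\epsilon)\tau$, and $hi\gets j$ otherwise.
> 3. Append $hi$ copies of $P$ to $\pi$, as main pools.
> 4. If $\pi$ is not full, estimate $\nu(e\mid\pi)$ for each $e\in P$. Remove from $P$ every element whose estimate is at most $\tau$.

> **Algorithm 4** REPORT
> 1. Let $\pi$ be the plan of record $(0,t)$.
> 2. Generate $\lceil3\Lambda/\epsilon\rceil$ independent candidates. For each, draw $R(\pi)\cap V_t$, and keep a uniformly random $k$-subset if it has more than $k$ elements.
> 3. Return the candidate of largest value.

Every estimate is the average of $\lceil C\Lambda/\epsilon^4\rceil$ fresh independent samples, for a large absolute constant $C$. A sample for $A(j)$ uses its own uniformly random $e\in P$, so every sample costs two queries. An estimate is *accurate* if its additive error is at most $1/8$ in GUARD, or at most $\epsilon\tau$ in PEELING.

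Lemma A.3 bounds the queries and the leftover of LEVEL-CONSTRUCT when its estimates are accurate. If a call is about to exceed either bound, or to use an empty pool, it aborts and returns the parent's plan with an empty leftover.

## 5 Analysis of the algorithm

The following two theorems concern one guess $\gamma$. They are proved in Appendices A and B.

**Theorem 5.1.** *Each update, including a call to REPORT, uses $O(\Lambda^7/\epsilon^7)$ queries.*

**Theorem 5.2.** *Condition on any history in which all completed estimates are accurate and $\mathrm{OPT}_t\ge\gamma$. With probability at least $1-n^{-3}$, REPORT returns a set of value at least $(1/2-6\epsilon)\gamma$.*

Appendix C combines them into the main result.

**Theorem 5.3.** *For every $\epsilon\in(0,1/2)$ there is a randomized fully dynamic algorithm for monotone submodular maximization under a cardinality constraint that makes $O(\epsilon^{-8}\log^8(n/\epsilon))$ queries in every update. Against any adaptive adversary, with probability at least $1-1/n$, it satisfies $f(S_t)\ge(1/2-\epsilon)\mathrm{OPT}_t$ for all $t$.*

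## 6 Deterministic algorithms

The next theorem, proved in Appendix D, shows that Theorem 5.3 cannot be derandomized, even at the price of an arbitrary constant factor.

**Theorem 6.1.** *Let $2\le\kappa\le k\le n$ be integers, and let $q\ge1$. Suppose a deterministic algorithm has approximation ratio greater than $3/\kappa$ and makes at most $nq$ queries on every stream of at most $n$ updates. Then*

$$q\ \ge\ \frac{1}{73\kappa^2k^2}\Big(\frac n{8k}\Big)^{\beta},\qquad\text{where }\beta=2^{-9\kappa^4}.$$

*This holds even if all insertions precede all deletions.*

For a constant ratio $\alpha$, take $\kappa=\lfloor3/\alpha\rfloor+1$. The bound is then polynomial in $n$, already for constant $k$.

We may also take $k=\kappa=\lfloor(\frac1{18}\log_2\log_2n)^{1/4}\rfloor$, which gives $q\ge2^{\Omega(\sqrt{\log n})}$. Hence a deterministic algorithm with $\mathrm{poly}(k,\log n)$ amortized queries has ratio $O((\log\log n)^{-1/4})$.

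The exponent $\beta$ must tend to zero with the ratio, by the following result. It is proved in Appendix E.

**Theorem 6.2.** *For every $\delta\in(0,1]$ there is a deterministic fully dynamic $2^{-O(1/\delta)}$-approximation that makes $2^{O(1/\delta)}n^\delta$ queries in every update, for every $k$.*

## 7 Conclusion and future work

With poly-logarithmically many queries per update, the optimal ratio $1/2$ survives an adaptive adversary and a worst-case bound on each update. Without randomness, a constant ratio is achievable with $O(n^\delta)$ queries for every $\delta>0$, but not with $n^{o(1)}$.

Our deterministic bounds do not match quantitatively. For small $\alpha$, the best exponent lies between $2^{-O(1/\alpha^4)}$ and $O(1/\log(1/\alpha))$. It also remains open whether Theorem 5.3 extends to matroids, and whether it can be achieved with few changes to the solution per update.

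## A Query complexity of the algorithm

The first lemma applies to any version of LEVEL-CONSTRUCT whose leftover has size at most $m_\ell$.

**Lemma A.1.**

1. *The input of a level-$\ell$ record has at most $(c+2)b^{\ell+1}$ elements.*
2. *Every element of $V_t$ is settled by an active record.*
3. *At most $a_\ell$ elements of the input of the active level-$\ell$ record lie outside $V_t$.*
4. *If LEVEL-CONSTRUCT makes at most $q|P|$ queries, with $q\ge1$, then maintaining the records takes $O(qcbT)$ queries in each update.*

*Proof.* The timestamps of a level-$\ell$ record and its parent differ by less than $2b^{\ell+1}$. The parent's leftover has at most $cb^{\ell+1}$ elements. This gives part 1.

For part 2, let $e\in V_t$. The intervals $(s',s]$ of the active records cover $\{1,\dots,t\}$, so one of them contains the insertion time of $e$. Then $e$ is in that record's input. Since $e$ stays live, it passes from each leftover to the next active input until it is settled. This must happen, because the leftover at level $0$ is empty.

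For part 3, the input is contained in $V_s$, and $t-s\le\sum_{j=1}^\ell2b^j\le a_\ell$.

For part 4, each level builds one record at a time. It spreads at most $q(c+2)b^{\ell+1}$ queries over $b^\ell$ updates. ∎

**Lemma A.2.** *Conditioned on the history up to the start of an estimate, the probability that it completes and is inaccurate is at most $2^{-C\Lambda}$.*

*Proof.* The distribution being sampled is determined when the estimate starts. The adversary may watch the sampling, but its later updates change neither that distribution nor the coins used.

The samples are therefore independent, and the permitted error is at least an $\epsilon^2$ fraction of their range. Hoeffding's inequality bounds the failure probability by $2e^{-2C\Lambda}\le2^{-C\Lambda}$. ∎

**Lemma A.3.** *Consider a call to LEVEL-CONSTRUCT with input $P_0$ in which all estimates are accurate.*

1. *Every appended pool has more than $m_\ell/2$ elements, and the leftover has at most $m_\ell$ elements.*
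2. *If a main pool $Q$ is appended directly after a plan $\pi'$, then $\frac1{|Q|}\sum_{e\in Q}\nu(e\mid\pi')\ge(1-4\epsilon)\tau$.*
3. *If the returned plan $\pi$ is not full, every settled element satisfies $\nu(e\mid\pi)\le(1+\epsilon)\tau$.*
4. *The call makes $O(\Lambda^2|P_0|/\epsilon^5)$ queries.*

*Proof.* Assume $|P_0|>m_\ell$, as otherwise there is nothing to prove.

*GUARD.* Consider stage $i$, and let $r=24\Lambda2^i$. The expected marginals of successive independent draws from $P$ are nonincreasing and sum to at most $\gamma$. Hence

$$\frac1{|P|}\sum_{e\in P}\mathbb E\,g(e\mid R(\sigma))\le\frac\gamma r .$$

By Markov's inequality, the average of $p_e$ over $P$ is at most $1/(24\Lambda)$. Each moved element has $p_e>1/4$, so the stage moves at most a $1/(6\Lambda)$ fraction of $P$. All stages together move at most $|P_0|/6$ elements.

GUARD runs only for $\ell\ge1$, where Lemma A.1 gives $|P_0|\le3m_\ell$. Thus $|Z|\le m_\ell/2$, and each guard pool has at least $5|P_0|/6>m_\ell/2$ elements. Part 1 now follows from the loop condition in Line 3 of Algorithm 1.

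*PEELING.* The binary search ends with $hi=lo+1$. If $lo\ge0$, then $A(lo)\ge(1-4\epsilon)\tau$. Since $A$ is nonincreasing, the same bound holds for all $0\le j<hi$, which is part 2. If the returned plan is not full, the settled elements are exactly those removed in Line 4. This gives part 3.

If Line 4 is executed, then $hi<k'$, and so $A(hi)<(1-2\epsilon)\tau$. Every retained element has $\nu(e\mid\pi)>(1-\epsilon)\tau$. The retained fraction is therefore at most $(1-2\epsilon)/(1-\epsilon)\le1-\epsilon$.

It follows that the sizes of $P$ over all calls to PEELING sum to at most $|P_0|/\epsilon$. Each call makes $O(\Lambda|P|)$ estimates, and GUARD makes at most $\Lambda|P_0|$. Each estimate costs $O(\Lambda/\epsilon^4)$ queries, which gives part 4. ∎

*Proof of Theorem 5.1.* By the abort rule, the bounds on the leftover and on the queries hold in every execution. Apply Lemma A.1 with $q=O(\Lambda^2/\epsilon^5)$, $c=O(\Lambda^4/\epsilon^2)$, $b=2$ and $T\le\Lambda$. REPORT adds $O(\Lambda/\epsilon)$ queries. ∎

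## B Approximation analysis of the algorithm

Fix a history as in Theorem 5.2. Then $V_t$ and the plan $\pi=(Q_1,\dots,Q_r)$ of record $(0,t)$ are fixed, and no call has aborted. The plans of the other active records are prefixes of $\pi$. All expectations below are over a fresh draw $R=R(\pi)=\{x_1,\dots,x_r\}$.

We first ignore deletions.

**Lemma B.1.** $\mathbb E\,g(R)\ge(1/2-3\epsilon)\gamma$.

*Proof.* Suppose that $\pi$ is full. By part 2 of Lemma A.3, each of the $k$ draws from main pools has expected marginal at least $(1-4\epsilon)\tau$. Thus $\mathbb E\,g(R)\ge(1-4\epsilon)\gamma/2$.

Suppose that $\pi$ is not full. Then no prefix of it is full. By Lemmas A.1 and A.3, every $e\in V_t$ satisfies $\nu(e\mid\pi)\le(1+\epsilon)\tau$. Choose $O\subseteq V_t$ with $|O|\le k$ and $g(O)=\gamma$, and let

$$O'=\{o\in O:g(o\mid R)\le\tau/\epsilon\}.$$

For each $o\in O$, Markov's inequality applied to the capped marginal gives $\Pr[o\notin O']\le\epsilon(1+\epsilon)\le2\epsilon$. By (3), $\mathbb E\,g(O')\ge(1-2\epsilon)\gamma$. On the other hand, (1) gives

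$$g(O')\le g(R)+\sum_{o\in O}\min\{g(o\mid R),\tau/\epsilon\}.$$

Taking expectations, we obtain $\mathbb E\,g(R)\ge(1-2\epsilon)\gamma-k(1+\epsilon)\tau\ge(1/2-3\epsilon)\gamma$. ∎

Next we show that the deletions cost little, whichever elements they hit.

**Lemma B.2.** $\mathbb E\,g(R\cap V_t)\ge\mathbb E\,g(R)-\epsilon\gamma$.

*Proof.* Define the *weight* of pool $Q_j$ as $w_j=\max_{e\in Q_j}\mathbb E\,g(e\mid\{x_1,\dots,x_{j-1}\})$. By (2) and the independence of the draws,

$$\mathbb E\,g(R)-\mathbb E\,g(R\cap V_t)\le\sum_j w_j\,\frac{|Q_j\setminus V_t|}{|Q_j|}.\tag{4}$$

Pools appended at level $0$ contain no deleted elements. For a pool appended at level $\ell\ge1$, Lemmas A.1 and A.3 bound the deleted fraction by $a_\ell/(m_\ell/2)=8/c$. It remains to bound the total weight of these pools.

An element $e$ that stays in $P$ through stage $i$ of GUARD has $p_e\le1/2$ in that stage. The stage appends $\Lambda$ copies of $\sigma$, which are drawn independently. The marginal of $e$ with respect to their union exceeds $\gamma/2^i$ only if it does so for each copy. This has probability at most $2^{-\Lambda}$. At every later position of the plan, the expected marginal of $e$ is therefore at most

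$$\gamma/2^i+2^{-\Lambda}\gamma\le2\gamma/2^i .$$

The bound $2\gamma/2^i$ also holds trivially for $i=0$.

*Guard pools.* The pools of stage $i$ consist of elements that stayed through stage $i-1$, so each has weight at most $4\gamma/2^i$. There are $24\Lambda^22^i$ of them. Over at most $\Lambda$ stages and $\Lambda$ active records, their total weight is at most $96\Lambda^4\gamma$.

*Main pools.* There are at most $k$ of them. Those from levels $\ell\ge1$ have weight at most $2\gamma/2^I$. The definition of $I$ implies $k/2^I<96\Lambda^3/\epsilon$, so their total weight is at most $192\Lambda^3\gamma/\epsilon$.

The right side of (4) is thus at most $(8/c)\cdot288\Lambda^4\gamma/\epsilon\le\epsilon\gamma$. ∎

*Proof of Theorem 5.2.* If $I=0$, there are no guard pools. Otherwise their number is at most

$$\Lambda\sum_{i=1}^I24\Lambda^22^i\le48\Lambda^32^I\le\epsilon k.$$

Hence $|R|\le(1+\epsilon)k$, and a candidate $S$ keeps each element of $R\cap V_t$ with probability at least $1-\epsilon$. By (3) and Lemmas B.1 and B.2,

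$$\mathbb E\,g(S)\ge(1-\epsilon)(1/2-4\epsilon)\gamma\ge(1/2-5\epsilon)\gamma .$$

Since $g\le\gamma$, we have $g(S)\ge(1/2-6\epsilon)\gamma$ with probability at least $\epsilon$. The probability that all candidates fail is at most $(1-\epsilon)^{3\Lambda/\epsilon}\le n^{-3}$. Finally, $f\ge g$. ∎

## C Combining the ingredients

We remove the guess in the standard way [BMKK14, LMN+20]. There is one copy of the data structure for each integer power $\gamma$ of $1+\epsilon$, created when it is first needed. The insertion and deletion of $e$ are sent to the copies with

$$\epsilon\gamma/k\le f(e)\le2\gamma .$$

There are $O(\epsilon^{-1}\log(k/\epsilon))$ such copies. Each copy measures time by the updates it receives.

Let $v$ be the largest value of a live element. If there is no live element or $v=0$, we report $\emptyset$. Otherwise we call REPORT on the copies with $v/2\le\gamma\le kv$ and return the best answer.

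Suppose $\mathrm{OPT}_t>0$, and consider the guess with

$$(1+\epsilon)\gamma\le\mathrm{OPT}_t<(1+\epsilon)^2\gamma\le2\gamma .$$

This copy is consulted, because $v\le\mathrm{OPT}_t\le kv$. It contains every live element except those of value below $\epsilon\gamma/k$. Its own optimum is therefore at least $\mathrm{OPT}_t-\epsilon\gamma\ge\gamma$.

*Proof of Theorem 5.3.* Each update involves $O(\Lambda/\epsilon)$ copies. By Theorem 5.1, it uses $O(\Lambda^8/\epsilon^8)$ queries.

The whole execution thus starts $O(n\Lambda^8/\epsilon^8)=2^{O(\Lambda)}$ estimates, and this bound is independent of $C$. For $C$ large enough, Lemma A.2 shows that all completed estimates are accurate with probability at least $1-n^{-2}$.

Apply Theorem 5.2 to the copy identified above at each of the at most $n$ times. With probability at least $1-2n^{-2}\ge1-1/n$, every reported set has value at least

$$\frac{1/2-6\epsilon}{(1+\epsilon)^2}\,\mathrm{OPT}_t\ge(1/2-7\epsilon)\,\mathrm{OPT}_t .$$

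Running the algorithm with $\epsilon/10$ in place of $\epsilon$ completes the proof. ∎

**Remark C.1 (querying only live elements).** Build each record entirely at its timestamp $s$, so that the query bounds become amortized. GUARD and the procedure of Appendix E query only subsets of the input, which is contained in $V_s$. In PEELING, replace $R(\pi)$ by $R(\pi)\cap V_s$ in the definition of $\nu$.

Lemma A.3 holds for the modified $\nu$, which is at least the original one. The analysis of a plan that is not full is therefore unchanged.

For a full plan, consider a main pool appended at time $s$. Every earlier draw that is live at time $t$ was also live at time $s$. The pool thus contributes at least $(1-4\epsilon)\tau-(8/c)(\tau/\epsilon)\ge(1-5\epsilon)\tau$ to $\mathbb E\,g(R\cap V_t)$. This again gives $\mathbb E\,g(R\cap V_t)\ge(1/2-4\epsilon)\gamma$.

## D Lower bound for deterministic algorithms

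Throughout this section, $K=3\kappa^2$ and $L=K^2=9\kappa^4$.

### D.1 From graph metrics to submodular functions

Let $\Gamma$ be any graph, with shortest-path distances that may be infinite. For a vertex set $X$, let $p_j(X)$ be the largest size of a subset of $X$ whose pairwise distances all exceed $2^j$. Define

$$G(X)=\sum_{j=1}^L\min\{p_j(X),\kappa\},\qquad H(s)=3\kappa\sum_{i=0}^{s-1}\max\{K-i,0\},$$

$$F_\Gamma(X)=\min\{G(X)+H(|X|),\ \kappa L\}.$$

The key fact is that the failure of $G$ to be submodular does not grow with the number $L$ of scales.

**Lemma D.1.** *For every $X$ and all distinct $u,v\notin X$,*

$$G(X+u+v)-G(X+u)-G(X+v)+G(X)\le3\kappa .$$

*Proof.* Adding one vertex increases $\min\{p_j,\kappa\}$ by $0$ or $1$. Each scale $j$ therefore contributes at most $1$ to the left side.

Let $Y=X+u+v$ and $y_j=p_j(Y)$, so that $y_0\ge y_1\ge\dots\ge y_{L+1}\ge1$. There are two cases in which scale $j$ contributes at most $0$.

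*Case $y_j\ge\kappa+2$.* Then $p_j(X)\ge\kappa$, and all four terms equal $\kappa$.

*Case $y_{j-1}=y_{j+1}$.* Choose $y_{j+1}$ centers in $Y$ with pairwise distances above $2^{j+1}$. They also form a largest subset of $Y$ with pairwise distances above $2^{j-1}$. Hence every vertex of $Y$ is within distance $2^{j-1}$ of a center, and we assign it to that center.

Two vertices with the same center are at distance at most $2^j$. Two vertices with different centers are at distance more than $2^{j+1}-2\cdot2^{j-1}=2^j$. On subsets of $Y$, the function $p_j$ therefore counts the classes of a partition that the subset meets. This function is monotone and submodular, and so is its minimum with $\kappa$.

Now let $z_j=\min\{y_j,\kappa+2\}$. Every scale outside these two cases has $z_{j-1}-z_{j+1}\ge1$. The number of such scales is at most

$$\sum_{j=1}^L(z_{j-1}-z_{j+1})=z_0+z_1-z_L-z_{L+1}\le2\kappa+2\le3\kappa .\qquad∎$$

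**Lemma D.2.** *For every graph $\Gamma$, the function $F_\Gamma$ is monotone and submodular, and $F_\Gamma(\emptyset)=0$. Moreover:*

1. *$F_\Gamma(X)$ depends only on the distances between vertices of $X$, and it equals $\kappa L$ if $|X|\ge K$.*
2. *If $X$ is a clique, then $F_\Gamma(X)\le L+3\kappa K|X|$.*
3. *If $X$ consists of $\kappa$ vertices with pairwise distances above $2^L$, then $F_\Gamma(X)=\kappa L$.*

*Proof.* We have $H(K)=3\kappa K(K+1)/2\ge\kappa L$ and $H(s)\le3\kappa Ks$. All claims except submodularity follow directly.

For submodularity, it suffices to show that for all $X$ and distinct $u,v\notin X$,

$$F_\Gamma(X+u+v)-F_\Gamma(X+u)\le F_\Gamma(X+v)-F_\Gamma(X).$$

If $|X|\ge K$, both sides are zero. If $s=|X|<K$, then $H(s+2)-2H(s+1)+H(s)=-3\kappa$. By Lemma D.1, the inequality then holds for the monotone function $G(\cdot)+H(|\cdot|)$. It is preserved by the concave nondecreasing map $z\mapsto\min\{z,\kappa L\}$. ∎

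### D.2 The adversary

Let $r=\lfloor k/\kappa\rfloor$ and $N=\lfloor n/(2r)\rfloor\ge1$. Then $\kappa r\le k\le2\kappa r$ and $2rN\le n\le4rN$.

The ground set is $U=[N]\times[r]$, and we call $v$ the vertex of the element $(v,i)$. For a graph $\Gamma$ on $[N]$, define

$$f_\Gamma(X)=\sum_{i=1}^rF_\Gamma(X_i),\qquad X_i=\{v:(v,i)\in X\}.$$

By Lemma D.2, each $f_\Gamma$ is a valid objective.

**Answering queries.** The adversary maintains a graph $\Gamma$, initially without edges. Let $\Delta=\lceil8qr^2K^2\rceil$. A vertex is *open* while its degree is below $\Delta$, and *closed* afterwards. Let $\Gamma^+$ be $\Gamma$ together with all edges between open vertices.

To *fix* a pair $u,v$, the adversary records their distance in $\Gamma^+$. If it is finite, the adversary adds to $\Gamma$ the missing edges of a shortest $u$–$v$ path in $\Gamma^+$. At most one edge is missing. Indeed, two missing edges would put three open vertices on the path, and the first and last of them would give a shortcut. New edges join open vertices, so degrees in $\Gamma$ never exceed $\Delta$.

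To answer a query $X$, the adversary fixes, one at a time, all pairs inside every $X_i$ with $|X_i|<K$. It computes the answer from the recorded distances, using part 1 of Lemma D.2. A query adds at most $rK^2/2$ edges.

**Lemma D.3.** *At any time, every graph $\Gamma'$ with $\Gamma\subseteq\Gamma'\subseteq\Gamma^+$ has all the recorded distances. Hence $f_{\Gamma'}$ agrees with all answers given so far.*

*Proof.* The graph $\Gamma$ only gains edges. The graph $\Gamma^+$ only loses edges, since each new edge of $\Gamma$ was already in $\Gamma^+$.

Consider a fixed pair. The graph $\Gamma'$ is a subgraph of the graph in which its distance was recorded, so the distance in $\Gamma'$ is no smaller. If the recorded distance is finite, then $\Gamma'$ contains the chosen path, so it is no larger. ∎

**The stream.** The adversary first inserts all of $U$. Then, as long as the reported solution contains an element with a closed vertex, it deletes one such element.

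*Proof of Theorem 6.1.* The stream has at most $2rN\le n$ updates. By Lemma D.3, every finite prefix of the interaction is an execution of the algorithm on a valid instance. Hence the reported sets are feasible, and the algorithm makes at most $nq$ queries.

The degrees in $\Gamma$ therefore sum to at most $nqrK^2\le4Nqr^2K^2$. At most $N/2$ vertices are closed. For each open vertex, all $r$ of its elements are live.

When the stream ends, the reported solution $S$ uses only open vertices. Let $\Gamma'$ be $\Gamma$ together with a clique on these vertices. Then $\Gamma\subseteq\Gamma'\subseteq\Gamma^+$. The algorithm is deterministic, so by Lemma D.3 it also reports $S$ when run on the fixed function $f_{\Gamma'}$ and this fixed stream. By part 2 of Lemma D.2,

$$f_{\Gamma'}(S)\le rL+3\kappa Kk\le rL+6\kappa^2Kr=3rL .$$

Degrees in $\Gamma'$ are at most $\Delta+k-1$, so a ball of radius $2^L$ has at most $(\Delta+k)^{2^L}$ vertices. Suppose that $\kappa(\Delta+k)^{2^L}\le N/2$. Then we can greedily choose $\kappa$ open vertices with pairwise distances above $2^L$. Their $\kappa r\le k$ elements are live and have value $\kappa rL$. The ratio of $S$ is then at most $3/\kappa$, a contradiction.

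Since $\beta=2^{-L}$, we conclude that

$$\Delta+k>\Big(\frac N{2\kappa}\Big)^{\beta}\ge\Big(\frac n{8k}\Big)^{\beta}.$$

Finally, $rK\le3\kappa k$ gives $\Delta+k\le72q\kappa^2k^2+1+k\le73q\kappa^2k^2$. ∎

## E The deterministic algorithm

We keep the guess $\gamma$, the function $g$, the threshold $\tau$ and the levels of Section 4. Only the parameters, LEVEL-CONSTRUCT and REPORT change.

### E.1 Threshold trees

Let $\phi\le\gamma$ be monotone and submodular with $\phi(\emptyset)=0$. Take a complete $b$-ary tree of height $h$. A node $v$ at depth $j$ has a threshold $\theta_v=\theta/2^j$ and a list $S_v$, initially empty. We say that $v$ *wants* $e$ if $\phi(e\mid S_v)\ge\theta_v$.

> **Algorithm 5** TREE$(P,\phi,\theta,h)$
>
> For each $e\in P$:
> 1. If the root does not want $e$, *reject* $e$.
> 2. Otherwise, start at the root. While some child of the current node wants $e$, move to the first such child. Append $e$ to the list of the last node reached.

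The procedure uses $O((1+hb)|P|)$ queries, and the lists are disjoint. Every rejected element satisfies $\phi(e\mid S_{\rm root})<\theta$ at the end.

**Lemma E.1.** *The lists contain at most $2(2b)^h\gamma/\theta$ elements in total. Every leaf $u$ satisfies $\phi(S_u)\ge2^{-h}\phi(S_{\rm root})$.*

*Proof.* Every node satisfies $|S_v|\theta_v\le\phi(S_v)\le\gamma$. The nodes at depth $j$ thus hold at most $(2b)^j\gamma/\theta$ elements, and summing over $j$ gives the first claim.

Let $u$ be any child of $v$. An element was appended to $S_v$ only when $u$ did not want it. By submodularity, its marginal with respect to the final list $S_u$ is below $\theta_v/2$. By (1),

$$\phi(S_v)\le\phi(S_u)+|S_v|\theta_v/2\le\phi(S_u)+\phi(S_v)/2 .$$

Hence $\phi(S_u)\ge\phi(S_v)/2$, and the second claim follows by induction. ∎

### E.2 Proof of Theorem 6.2

Set

$$d=\lceil5/\delta\rceil,\qquad b=\max\{16,\lceil n^{1/d}\rceil\},\qquad\eta=\frac1{4d^2\,4^d},\qquad c=\frac{16d\,4^db^2}{\eta}.$$

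Then $T\le d$. For $0\le i\le d$, let $\theta_i=\gamma(2k)^{-i/d}$. We have $\theta_0=\gamma$, $\theta_d=\tau$ and $\theta_{i-1}/\theta_i\le2b$.

> **Algorithm 6** Deterministic LEVEL-CONSTRUCT$(\ell,P)$
>
> Set $W,Z\gets\emptyset$. For each stage $i=1,\dots,d$:
> 1. Let $h$ be the least nonnegative integer with $b^h\ge a_\ell\theta_{i-1}/(\eta\gamma)$.
> 2. Run TREE$(P,\ g(\cdot\mid W),\ \theta_i,\ h)$.
> 3. Add the root's list to $W$ and all other lists to $Z$. Replace $P$ by the set of rejected elements.
>
> Return the $d$ trees as the summary, with leftover $Z$.

REPORT considers each of the at most $d^2$ trees of the active records. In each tree, it picks the leaf whose list has the fewest deleted elements. It takes the first $k$ elements of that list, or the whole list if it is shorter, and discards the deleted ones. It returns the best set obtained.

**Size of the leftover.** Since $\ell\le d-1$,

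$$\frac{a_\ell\theta_{i-1}}{\eta\gamma}\le16d^24^db^{d-1}\le16^{d+1}b^{d-1}\le b^{2d}.$$

Thus $h\le2d$ in every stage. A stage with $h=0$ adds nothing to $Z$, and this covers all stages at level $0$. If $h\ge1$, then $b^h<b\,a_\ell\theta_{i-1}/(\eta\gamma)$. By Lemma E.1, the stage adds at most

$$2\cdot4^d\cdot\frac{b\,a_\ell}{\eta}\cdot\frac{\theta_{i-1}}{\theta_i}\le\frac{16\cdot4^d\,b^{\ell+2}}{\eta}=\frac{m_\ell}d$$

elements. Hence $|Z|\le m_\ell$, and Lemma A.1 applies.

**Approximation.** Suppose $\mathrm{OPT}_t\ge\gamma$. Let $W_\ell$ be the final set $W$ of the active level-$\ell$ record. An element settled by this record either lies in $W_\ell$ or was rejected in stage $d$. In both cases $g(e\mid W_\ell)\le\tau$. Every live element is settled, so (1) and subadditivity give

$$\gamma\le\sum_\ell g(W_\ell)+k\tau .$$

Each $g(W_\ell)$ is the sum of the root values of its $d$ trees, where each root is measured by its own function $\phi=g(\cdot\mid W)$. Some tree, say at level $\ell$ and stage $i$, therefore has $\phi(S_{\rm root})\ge\gamma/(2d^2)$.

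Let $S$ be the set that REPORT takes from this tree, before deleted elements are discarded. If $S$ is an entire leaf list, Lemma E.1 gives $\phi(S)\ge4^{-d}\gamma/(2d^2)=2\eta\gamma$. Otherwise $\phi(S)\ge k\theta_i/2^h\ge4^{-d}\gamma/2\ge2\eta\gamma$.

At most $a_\ell$ elements of the tree have been deleted, and its $b^h$ leaf lists are disjoint. Thus $S$ loses at most $a_\ell/b^h$ elements. Every element entering stage $i$ has $\phi(e)\le\theta_{i-1}$, because either $i=1$ or it was rejected in stage $i-1$. The loss is therefore at most $a_\ell\theta_{i-1}/b^h\le\eta\gamma$, and

$$f(S\cap V_t)\ge g(S\cap V_t)\ge\phi(S\cap V_t)\ge\eta\gamma .$$

We remove the guess as in Appendix C, with $\epsilon=1/20$. The resulting ratio is at least $\eta/2=2^{-O(1/\delta)}$.

**Queries.** Algorithm 6 makes $O(d^2b|P|)$ queries, and REPORT makes at most $d^2$. By Lemma A.1, each copy makes $2^{O(d)}b^4$ queries per update. An update involves $O(\log n)=O(db)$ copies. The total is $2^{O(d)}b^5\le2^{O(1/\delta)}n^\delta$. ∎
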